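# The regular simplex is the optimal k-level quantizer of a Gaussian vector

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Tarpey's 1998 conjecture: for every $k\le n+1$, the optimal $k$-point quantizer of $N(0,I_n)$ is a centered regular simplex. This was known only for $k\le3$. We also prove the Standard Simplex Conjecture for every number of cells at small correlation, uniformly in the dimension. Both results follow from a Gaussian multi-bubble inequality with unequal surface tensions, which we obtain by integrating an entropy inequality along the heat flow.

## 1. Introduction

### Notation

Fix $k\ge2$. Let $\Delta\subset\mathbb R^k$ be the probability simplex and $u=(1/k,\dots,1/k)$. Let $\Pi$ be the orthogonal projection onto $V=\{v\in\mathbb R^k:\sum_i v_i=0\}$. Matrices carry the Frobenius inner product and norm. The vector $X$ is standard Gaussian with law $\gamma$, and $\varphi,\Phi$ are the standard normal density and distribution function.

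A *quantizer* is a measurable map $f:\mathbb R^n\to\Delta$. Partitions are the quantizers with values in the vertices of $\Delta$. Define
$$p_i=\mathbb E f_i(X),\qquad z_i=\mathbb E[f_i(X)X],\qquad D(f)=\sum_{i:\,p_i>0}\frac{|z_i|^2}{p_i}.$$
We call $p=p(f)$ the vector of *masses*. The $k\times n$ matrix with rows $z_i$ is denoted $Z=Z(f)$, and its columns lie in $V$.

Let $\mu_k$ be the expected maximum of $k$ independent standard normal variables, and put
$$\lambda=\frac{\mu_k}{k-1}=k\int_{\mathbb R}\varphi^2\Phi^{k-2},\qquad D_k=k(k-1)\lambda^2=\frac{k}{k-1}\mu_k^2 .$$
The integral formula is an integration by parts.

A *simplex partition* $s$ assigns $x$ to the index maximizing $(Ox)_i$, where $O$ is a $k\times n$ matrix with $OO^T=\Pi$. It exists when $n\ge k-1$. By symmetry, $p(s)=u$, $Z(s)=\lambda O$ and $D(s)=D_k$.

### Previous results

Tarpey [1, §5.1] conjectured that the $n+1$ points minimizing $\mathbb E\min_i|X-m_i|^2$ in $\mathbb R^n$ form a centered regular simplex. The two-point case is due to Flury [2]. Gou and Long [3] recently proved the three-point case with computer assistance, and showed that their bound cannot be tight for the tetrahedron. For codewords of equal norm, the problem is the simplex mean width conjecture, proved by Mulgund [4]. Heilman [5] lists the version with equal masses as open.

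The *noise stability* of $f$ is $N_\rho(f)=\mathbb E\langle f(X),f(X')\rangle$, where $X,X'$ are $\rho$-correlated standard Gaussian vectors. The Standard Simplex Conjecture of Isaksson and Mossel [6] says that simplex partitions maximize $N_\rho$ among equal-mass partitions when $\rho>0$, and minimize it among all partitions when $\rho<0$. For $k=2$ this is Borell's theorem. For $k=3$ it was proved for small $\rho>0$ by Heilman and Tarter [7], and for $-1/2\le\rho\le2/5$ by Heilman [8]. The cases $k\ge4$ have remained open [5].

Milman and Neeman [9] proved that translated simplex partitions minimize Gaussian perimeter for given masses. Recent preprints treat the spherical and Euclidean analogues, and one of them [10] also proceeds through a first-moment inequality.

### New results

**Theorem 1 (Tarpey's conjecture).** Every quantizer satisfies $D(f)\le D_k$, with equality if and only if $f$ is almost everywhere a simplex partition. Consequently, for all $m_1,\dots,m_k\in\mathbb R^n$,
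$$\mathbb E\min_i|X-m_i|^2\ \ge\ n-\frac{k}{k-1}\mu_k^2 .$$
Equality holds if and only if the $m_i$ are the vertices of a regular simplex with center $0$ and circumradius $\sqrt{D_k}$.

**Theorem 2 (Standard Simplex Conjecture for small correlation).** For every $k$ there is $\rho_k>0$ such that the following holds for all $n\ge k-1$, all quantizers $f$ on $\mathbb R^n$, and any simplex partition $s$.

1. If $0<\rho\le\rho_k$ and $p(f)=u$, then $N_\rho(f)\le N_\rho(s)$.
2. If $-\rho_k\le\rho<0$, then $N_\rho(f)\ge N_\rho(s)$.

In both cases equality holds only if $f$ is almost everywhere a simplex partition.

By the reduction in [6, Theorem 1.10], this also gives the Plurality is Stablest conjecture for any number of candidates at small correlation. We do not compute $\rho_k$, and we make no claim for larger $|\rho|$.

For a partition $A=(A_1,\dots,A_k)$ into sets of finite Gaussian perimeter, let $\sigma_{ij}(A)$ be the Gaussian surface area of $\partial^*A_i\cap\partial^*A_j$. Here $\partial^*$ is the reduced boundary.

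**Theorem 3 (unequal surface tensions).** Let $f$ be a quantizer on $\mathbb R^n$. Let $A$ be such a partition, in any dimension, with the same masses as $f$. Then for all $m_1,\dots,m_k\in\mathbb R^n$,
$$\sum_i\langle z_i(f),m_i\rangle\ \le\ \sum_{i<j}|m_i-m_j|\,\sigma_{ij}(A).$$

Suppose the $m_i$ are distinct and $f$ is the partition by $\arg\max_i(c_i+\langle m_i,x\rangle)$. By the divergence theorem, the left side then equals $\sum_{i<j}|m_i-m_j|\sigma_{ij}(f)$. So this partition minimizes the perimeter with tensions $|m_i-m_j|$ for its masses. Equal tensions give the inequality of [9].

To my knowledge, Theorems 1 and 2 are new for every $k\ge4$, and Theorem 3 is new for general tensions.

### Method

Mezghani, Nossek and Swindlehurst [11] analyze the sign quantizer by expanding its exact output probabilities around zero SNR and substituting the expansion into the entropy. The coefficients are Gaussian moments of the cells.

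For a general quantizer, the output law given the signal $\varepsilon x$ is
$$P_\varepsilon(x)=\mathbb E f(\varepsilon x+X)=p+\varepsilon Zx+O(\varepsilon^2|x|^2).\tag{1}$$
For a standard Gaussian signal, the leading drop in a concave entropy $H$ is therefore
$$\tfrac12\varepsilon^2\operatorname{tr}\big(Z^T(-\nabla^2H(p))Z\big).\tag{2}$$
For Shannon entropy the trace is $D(f)$. For one sign bit it is the factor $2/\pi$ of [11].

The trace in (2) also appears in Itô's formula. We work with a different family of entropies, for which this trace has a sharp bound at every $p$ (§§2–3). Integrating that bound from zero to infinite SNR gives Theorem 3 (§4). A suitable comparison partition then gives Theorem 1 (§§5–6). Controlling the higher terms of the Hermite expansion gives Theorem 2 (§7).

## 2. A family of entropies

Let $Q$ be a positive semidefinite operator on $V$, and let $G\sim N(0,Q)$. Define
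$$F_Q(c)=\mathbb E\max_i(c_i+G_i),\qquad H_Q(p)=\inf_{c\in V}\{F_Q(c)-\langle p,c\rangle\}.$$
Then $0\le H_Q(p)\le F_Q(0)$ and $H_{tQ}=\sqrt t\,H_Q$. Writing $G=Q^{1/2}X$ shows that $H_Q(p)$ is continuous in $Q$.

Let $M$ be a $k\times n$ matrix with columns in $V$, and let $f$ have masses $p$. We have $\langle f(x),c+Mx\rangle\le\max_i(c+Mx)_i$. Taking expectations and minimizing over $c$ gives
$$\langle Z(f),M\rangle\le H_{MM^T}(p).\tag{3}$$

Now let $Q$ be positive definite on $V$, and let all $p_i>0$. The function $F_Q(c)$ is smooth in $(Q,c)$. Its Hessian in $c\in V$ is positive definite, because the second derivative of $\max_i c_i$ in any nonzero direction of $V$ is a nonzero positive measure. Moreover,
$$F_Q(c)-\langle p,c\rangle\ge\max_ic_i-\langle p,c\rangle,$$
and the right side is coercive on $V$.

Hence there is a unique minimizer $c=c(Q,p)$, and it depends smoothly on $(Q,p)$. The first-order condition says that $\arg\max_i(c_i+G_i)$ has law $p$. So, for $M=Q^{1/2}$, the partition by $\arg\max_i(c+Mx)_i$ attains equality in (3).

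Put $L=\nabla^2F_Q(c(Q,p))$, regarded as an operator on $V$. Legendre duality, the heat equation and the envelope theorem give
$$\nabla_p^2H_Q(p)=-L^{-1},\qquad \frac{d}{dt}\Big|_{t=0}H_{Q+tB}(p)=\tfrac12\operatorname{tr}(LB),\qquad \operatorname{tr}(LQ)=H_Q(p).\tag{4}$$
The last identity follows from the second by taking $B=Q$ and using homogeneity.

## 3. A sharp low-SNR inequality

**Proposition 4.** For each $p$ in the interior of $\Delta$, the map $Q\mapsto H_Q(p)$ is concave.

The proof is an instance of the matrix-valued Prékopa and Brascamp–Lieb inequalities of Raufi [12] and Cordero-Erausquin [13]. We include the argument.

Let $d=k-1$, let $v_1,\dots,v_k\in\mathbb R^d$ be affinely independent, and set
$$\psi(x)=\log\sum_ie^{\alpha_i+\langle v_i,x\rangle},\qquad g=\nabla^2\psi\succ0 .$$
All derivatives of $\psi$ of positive order are bounded. For a $d\times d$ matrix $Y$, write
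$$\psi_4[Y]=\sum_{a,b,j,l}\psi_{abjl}Y_{ab}Y_{jl},\qquad \psi_3[Y]_a=\sum_{j,l}\psi_{ajl}Y_{jl},$$
where subscripts on $\psi$ inside the sums denote partial derivatives.

**Lemma 5.** At every point, $\psi_4[Y]\le\langle g^{-1}\psi_3[Y],\psi_3[Y]\rangle$.

*Proof.* Both sides depend only on the symmetric part of $Y$, so assume $Y$ is symmetric. The derivatives of $\psi$ are the cumulants of a random vector supported on $\{v_1,\dots,v_k\}$. Let $\xi$ be this vector minus its mean, and let $q=\xi^TY\xi$. Then
$$g=\mathbb E\xi\xi^T,\qquad \psi_3[Y]=\mathbb E[q\xi],\qquad \psi_4[Y]=\operatorname{Var}q-2\operatorname{tr}(YgYg).$$
Every function on an affinely independent set is affine, so $q-\mathbb Eq=\langle w,\xi\rangle$ for some $w$. Thus $\psi_3[Y]=gw$, and the right side of the claim is $w^Tgw=\operatorname{Var}q$. Finally, $\operatorname{tr}(YgYg)=|g^{1/2}Yg^{1/2}|^2\ge0$. ∎

For vector fields $v,w:\mathbb R^d\to\mathbb R^d$, put
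$$(v,w)_g=\int v^Tgw\,d\gamma,\qquad \|\nabla v\|_g^2=\sum_j\|\partial_jv\|_g^2 .$$

**Lemma 6.** If $v$ is smooth, $\|v\|_g<\infty$, and $v$ is $g$-orthogonal to all constant fields, then $\|v\|_g\le\|\nabla v\|_g$.

*Proof.* The adjoint of $-\partial_j$ is $\delta_j=\partial_j+g^{-1}(\partial_jg)-x_j$. It satisfies
$$\partial_l\delta_j-\delta_j\partial_l=\partial_l(g^{-1}\partial_jg)-\mathbf 1_{j=l}.$$
Let $\mathcal L=\sum_j\delta_j\partial_j$. For $w\in C_c^\infty$ with Jacobian matrix $Y$, two integrations by parts give
$$\|\mathcal Lw\|_g^2=\sum_{j,l}\|\partial_j\partial_lw\|_g^2+\|\nabla w\|_g^2-\int\Big(\psi_4[Y]-\langle g^{-1}\psi_3[Y],\psi_3[Y]\rangle\Big)d\gamma .$$
By Lemma 5, $\|\mathcal Lw\|_g\ge\|\nabla w\|_g$. Hence
$$|(v,\mathcal Lw)_g|\le\|\nabla v\|_g\|\nabla w\|_g\le\|\nabla v\|_g\|\mathcal Lw\|_g .$$

It remains to show that $\mathcal L(C_c^\infty)$ is dense in the orthogonal complement of the constants. Suppose $\|h\|_g<\infty$ and $h$ is orthogonal to $\mathcal L(C_c^\infty)$. Then $\mathcal Lh=0$ in distributions, so $h$ is smooth by elliptic regularity. For a scalar cutoff $\chi$, testing the equation against $\chi^2h$ gives
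$$\|\nabla(\chi h)\|_g=\big\||\nabla\chi|\,h\big\|_g .$$
Take $\chi=1$ on larger and larger balls, with $\sup|\nabla\chi|\to0$. It follows that $h$ is constant. ∎

*Proof of Proposition 4.* Replace $\max_ic_i$ in the definition of $F_Q$ by $\varepsilon\log\sum_ie^{c_i/\varepsilon}$, and call the resulting functions $F^\varepsilon$ and $H^\varepsilon$. They differ from $F$ and $H$ by at most $\varepsilon\log k$. By continuity, it suffices to prove that $H^\varepsilon_Q(p)$ is concave on positive definite $Q$.

Fix $Q$ and a symmetric direction $B$, and let $c_0$ be the minimizer defining $H^\varepsilon_Q(p)$. Identify $V$ with $\mathbb R^d$, use the coordinates $c=c_0+Q^{1/2}x$, and put
$$\psi(x)=\log\sum_i\exp\big((c_0+Q^{1/2}x)_i/\varepsilon\big),\qquad Y=Q^{-1/2}BQ^{-1/2}.$$
This $\psi$ has the form considered above.

For $F(t,c)=F^\varepsilon_{Q+tB}(c)$, the second derivative of the minimum over $c$ is $F_{tt}-\langle F_{cc}^{-1}F_{tc},F_{tc}\rangle$. By the heat equation, this gives
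$$\frac4\varepsilon\,\frac{d^2}{dt^2}\Big|_{t=0}H^\varepsilon_{Q+tB}(p)=\int\psi_4[Y]\,d\gamma-\langle\bar g^{-1}\beta,\beta\rangle,\tag{5}$$
where $\bar g=\int g\,d\gamma$ and $\beta=\int\psi_3[Y]\,d\gamma$.

Gaussian integration by parts shows that
$$\int gYx\,d\gamma=\beta,\qquad \|Yx\|_g^2=\operatorname{tr}(Y\bar gY)+\int\psi_4[Y]\,d\gamma .$$
So the field $v(x)=Yx-\bar g^{-1}\beta$ is orthogonal to the constants. Since $\|\nabla v\|_g^2=\operatorname{tr}(Y\bar gY)$, the right side of (5) equals $\|v\|_g^2-\|\nabla v\|_g^2$. This is nonpositive by Lemma 6. ∎

We can now bound the coefficient in (2).

**Proposition 7.** Let $Q$ be positive definite on $V$, and let $f$ have positive masses $p$. Then
$$\operatorname{tr}\big(Z^T(-\nabla^2H_Q(p))Z\big)\le H_Q(p).$$

*Proof.* Take $M=L^{-1}Z$. By (3), Proposition 4 and (4),
$$\begin{aligned}\operatorname{tr}(Z^TL^{-1}Z)\le H_{MM^T}(p)&\le H_Q(p)+\tfrac12\operatorname{tr}\big(L(MM^T-Q)\big)\\&=\tfrac12H_Q(p)+\tfrac12\operatorname{tr}(Z^TL^{-1}Z).\end{aligned}$$
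Rearranging proves the claim. ∎

## 4. Proof of Theorem 3

For two cells, the following is the semigroup approach to Gaussian isoperimetry of Bakry and Ledoux [14]; see also Eldan [15].

Let $J=\varphi\circ\Phi^{-1}$. We use three standard facts.

- A set of Gaussian measure $a$ has first moment of length at most $J(a)$, by comparison with a half-space.
- Its Gaussian perimeter is at least $J(a)$, by Gaussian isoperimetry.
- In a finite partition of locally finite perimeter, almost every point of $\partial^*A_i$, for surface measure, lies in exactly one other $\partial^*A_j$. At such a point, $A_i$ and $A_j$ blow up to complementary half-spaces [16, Theorems 3.59 and 4.17].

Discard the cells of mass zero. If only one cell remains, there is nothing to prove. Since $\sum_iz_i=0$, we may translate the $m_i$ so that $\sum_im_i=0$. By (3), it suffices to prove
$$H_Q(p)\le\sum_{i<j}d_{ij}\,\sigma_{ij}(A),\qquad\text{where } d_{ij}=|Q^{1/2}(e_i-e_j)|.\tag{6}$$
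By continuity, we may assume that $Q$ is positive definite on $V$.

First, for every interior point $q\in\Delta$ and every index $j$,
$$H_Q(q)\le\sum_id_{ij}\,J(q_i).\tag{7}$$
Indeed, let $\tilde m_i$ be the rows of $Q^{1/2}$. Let $\tilde z_i$ be the moments of the partition with masses $q$ that attains equality in (3). Then $H_Q(q)=\sum_i\langle\tilde z_i,\tilde m_i-\tilde m_j\rangle$, and $|\tilde z_i|\le J(q_i)$.

Let $W_t$ be a standard Brownian motion in the space containing $A$. For $t<1$, let $p_t$ and $Z_t$ be the masses and moment matrix of the partition
$$x\mapsto\big(\mathbf 1_{A_i}(W_t+\sqrt{1-t}\,x)\big)_i .$$
Thus $p_t$ is the conditional law, given $W_t$, of the cell containing $W_1$. It stays in the interior of $\Delta$ and satisfies
$$p_0=p,\qquad dp_t=(1-t)^{-1/2}Z_t\,dW_t .$$
This is the infinitesimal form of (1).

By Itô's formula, the drift of $H_Q(p_t)/\sqrt{1-t}$ is
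$$\frac{H_Q(p_t)-\operatorname{tr}\big(Z_t^T(-\nabla^2H_Q(p_t))Z_t\big)}{2(1-t)^{3/2}}.$$
It is nonnegative by Proposition 7. The process is bounded on each interval $[0,t_0]$ with $t_0<1$, so it is a submartingale. Therefore
$$H_Q(p)\le(1-t)^{-1/2}\,\mathbb EH_Q(p_t).\tag{8}$$

Let $\varphi_\tau$ be the density of $N(0,\tau I)$, and let $d\mathcal H$ be surface measure. Isoperimetry for the Gaussian measure $N(W_t,(1-t)I)$ gives
$$J(p_{t,i})\le\sqrt{1-t}\int_{\partial^*A_i}\varphi_{1-t}(y-W_t)\,d\mathcal H(y).$$
Let $j(x)$ be the index of the cell containing $x$. Insert (7) into (8) with $j=j(W_t)$, and use the last bound. Fubini's theorem and Bayes' formula yield
$$H_Q(p)\le\sum_i\int_{\partial^*A_i}\mathbb E\big[d_{i,j(W_t)}\,\big|\,W_1=y\big]\,\varphi_1(y)\,d\mathcal H(y).$$

Given $W_1=y$, the law of $(W_t-y)/\sqrt{1-t}$ is $N(-\sqrt{1-t}\,y,\,tI)$. As $t\to1$, this converges to $\gamma$ in total variation. So for $y\in\partial^*A_i\cap\partial^*A_j$, the conditional expectation tends to $d_{ij}/2$.

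The integrands are bounded and the Gaussian perimeters are finite. By dominated convergence, the right side tends to $\sum_i\sum_{j\ne i}d_{ij}\sigma_{ij}/2$. This proves (6). ∎

## 5. The inequality $D(f)\le D_k$

For the cells of positive mass, take $m_i=z_i/p_i$. Since $\sum_ip_im_i=0$,
$$D(f)=\sum_i\langle z_i,m_i\rangle=\sum_{i<j}p_ip_j|m_i-m_j|^2 .$$
Theorem 3 and Cauchy–Schwarz then give
$$D(f)\le\sum_{i<j}\frac{\sigma_{ij}(A)^2}{p_ip_j}\tag{9}$$
for every finite-perimeter partition $A$ with masses $p$. The sums run over cells of positive mass. It remains to find one good partition for each $p$.

Put $y(s)=-\log\Phi(s)$, a decreasing bijection from $\mathbb R$ to $(0,\infty)$. Put $r=\varphi/\Phi=-y'$, and define $U$ by $U(y(s))=r(s)$.

**Lemma 8.** The function $\Theta(y)=U(y)^2/y$, with $\Theta(0)=0$, is continuous, increasing and strictly concave on $[0,\infty)$.

*Proof.* For a standard normal variable $\xi$, put
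$$h=s+r=\mathbb E[s-\xi\mid\xi\le s]>0,\qquad v=1-rh=\operatorname{Var}(\xi\mid\xi\le s)>0,$$
and $q=h^2-v$. Differentiating in $s$ gives $r'=-rh$, $h'=v$ and $v'=rq$. Consequently
$$(\Phi q)'=2hv\,\Phi,\qquad (\Phi q')'=(2v^2+3rhq)\,\Phi .$$
Since $r=O(1+|s|)$, both $\Phi q$ and $\Phi q'$ vanish at $-\infty$. The first identity therefore gives $q>0$, and then the second gives $q'>0$.

Using $dy/ds=-r$, we find
$$\frac{dU^2}{dy}=2rh,\qquad \frac{d^2U^2}{dy^2}=2q .$$
So $(U^2)'$ is increasing and strictly concave in $y$. Both $U^2$ and $(U^2)'$ tend to $0$ as $y\to0$. The lemma follows from $\Theta(y)=\int_0^1(U^2)'(\theta y)\,d\theta$. ∎

Let $A$ be the partition of $\mathbb R^k$ that assigns $x$ to the index minimizing $y(x_i)/p_i$, among the indices with $p_i>0$. The variables $y(X_i)$ are independent standard exponentials, so $A$ has masses $p$. Each cell is a finite intersection of smooth domains.

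The interface between cells $i$ and $j$ is parametrized by
$$y(x_i)=p_it,\qquad y(x_j)=p_jt,\qquad y(x_l)\ge p_lt\ \ (l\ne i,j),\qquad t>0.$$
Write $U_i=U(p_it)$. In the $(x_i,x_j)$-plane, the length element is $(p_i^2/U_i^2+p_j^2/U_j^2)^{1/2}dt$. The Gaussian density, integrated over the other coordinates, is $U_iU_je^{-t}$. Hence
$$\sigma_{ij}(A)=\int_0^\infty e^{-t}\sqrt{p_i^2U_j^2+p_j^2U_i^2}\;dt<\infty .$$

The substitution $t=ky(s)$ gives $\int_0^\infty e^{-t}U(t/k)\,dt=k\int\varphi^2\Phi^{k-2}=\lambda$. By Cauchy–Schwarz,
$$\sigma_{ij}(A)^2\le\lambda\int_0^\infty e^{-t}\,\frac{p_i^2U_j^2+p_j^2U_i^2}{U(t/k)}\,dt .$$
Substituting into (9) gives
$$D(f)\le\lambda\int_0^\infty\frac{te^{-t}}{U(t/k)}\sum_{i=1}^k(1-p_i)\,\Theta(p_it)\,dt .\tag{10}$$
Cells of mass zero contribute nothing, because $\Theta(0)=0$.

By Lemma 8, $x\mapsto(1-x)\Theta(xt)$ is strictly concave on $[0,1]$. Jensen's inequality gives
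$$t\sum_i(1-p_i)\Theta(p_it)\le(k-1)\,t\,\Theta(t/k)=k(k-1)\,U(t/k)^2 .$$
Thus (10) yields
$$D(f)\le k(k-1)\lambda^2=D_k,$$
and the inequality is strict unless $p=u$.

## 6. Stability and the equality case

For a quantizer $f$, put
$$S=(ZZ^T)^{1/2},\qquad \delta=(k-1)\lambda^2-|Z|^2,\qquad \eta=|p-u|^2 .$$

We will use the partition of $\mathbb R^k$ by $\arg\max_i(c_i+x_i)$. Let $\pi(c)$ be its vector of masses, and set
$$w_{ij}(c)=\int_{\mathbb R}\varphi(t-c_i)\varphi(t-c_j)\prod_{l\ne i,j}\Phi(t-c_l)\,dt .$$
Its interface areas are $\sqrt2\,w_{ij}(c)$, and
$$\partial_j\pi_i=-w_{ij}\ \ (j\ne i),\qquad \partial_i\pi_i=\sum_{l\ne i}w_{il},\qquad w_{ij}(0)=\lambda/k.\tag{11}$$

**Lemma 9.** There are $K_1,K_2>0$, depending only on $k$, such that every quantizer satisfies
$$|S-\lambda\Pi|^2\le K_1\delta+K_2\eta .$$

*Proof.* First suppose that $p$ lies in a small fixed neighborhood of $u$. Put
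$$\ell_{ij}=|z_i-z_j|,\qquad \alpha_{ij}(p)=\sqrt2\,k\,w_{ij}(c(\Pi,p)).$$
Apply Theorem 3 with $m_i=z_i$ and the partition just described. It gives
$$\sum_{i<j}\ell_{ij}^2=k|Z|^2\le\sum_{i<j}\alpha_{ij}\ell_{ij}.$$
Therefore
$$\sum_{i<j}(\ell_{ij}-\alpha_{ij})^2\le\sum_{i<j}\alpha_{ij}^2-k|Z|^2 .$$

Each $\alpha_{ij}$ is smooth in $p$, and $\alpha_{ij}(u)=\sqrt2\lambda$. The sum $\sum_{i<j}\alpha_{ij}^2$ is a symmetric function on $\Delta$, so its gradient vanishes at $u$. It thus equals $k(k-1)\lambda^2+O(\eta)$. It follows that
$$\sum_{i<j}(\ell_{ij}-\sqrt2\lambda)^2\le2k\delta+O(\eta).$$

Since $\sum_iz_i=0$,
$$S^2-\lambda^2\Pi=-\tfrac12\,\Pi\big(\ell_{ij}^2-2\lambda^2\mathbf 1_{i\ne j}\big)_{i,j}\,\Pi .$$
Also $\ell_{ij}\le2$, and comparing eigenvalues gives $|S-\lambda\Pi|\le\lambda^{-1}|S^2-\lambda^2\Pi|$. This proves the lemma for $p$ near $u$.

For all other $p$, $\eta$ is bounded below while $|S-\lambda\Pi|^2-K_1\delta$ is bounded above. So it suffices to enlarge $K_2$. ∎

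We have the identity $\delta+|S-\lambda\Pi|^2=2\lambda((k-1)\lambda-\operatorname{tr}S)$. With $\kappa=1/(1+K_1)$, Lemma 9 therefore gives
$$\delta\ \ge\ 2\kappa\lambda\big((k-1)\lambda-\operatorname{tr}S\big)-K_2\eta .\tag{12}$$

*End of the proof of Theorem 1.* Suppose $D(f)=D_k$. By §5, $p=u$. Then $D(f)=k|Z|^2$, so $\delta=\eta=0$, and Lemma 9 gives $S=\lambda\Pi$. Hence $O=Z/\lambda$ satisfies $OO^T=\Pi$, and
$$\mathbb E\langle f(X),OX\rangle=\langle Z,O\rangle=\mu_k=\mathbb E\max_i(OX)_i .$$
Ties have probability zero, so $f$ is almost everywhere the simplex partition defined by $O$.

Now let $m_1,\dots,m_k$ be any points, and let $f$ be their nearest-point partition. Then
$$\mathbb E\min_i|X-m_i|^2=n-D(f)+\sum_{i:\,p_i>0}p_i\,|m_i-z_i/p_i|^2\ \ge\ n-D_k .$$
Equality holds exactly when the $m_i$ are the rows of $k\lambda O$ for some $O$ with $OO^T=\Pi$. These are the centered regular simplices of circumradius $\sqrt{D_k}$. ∎

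Theorem 1 also identifies the best $k$-level receiver for the isotropic Gaussian channel at low SNR.

**Corollary 10.** Let $X,N$ be independent standard Gaussian vectors in $\mathbb R^n$, and let $R$ have conditional law $f(\varepsilon X+N)$. Then $I(X;R)\le D_k\varepsilon^2/2$ for every $\varepsilon$. Moreover, $I(X;R)/\varepsilon^2\to D(f)/2$ as $\varepsilon\to0$. So for $n\ge k-1$, the best low-SNR slope is attained exactly by simplex partitions.

*Proof.* Apply the Gaussian logarithmic Sobolev inequality to each coordinate of $P_\varepsilon$. Since $\nabla P_\varepsilon(x)=\varepsilon Z(f(\varepsilon x+\cdot))$,
$$I(X;R)\le\tfrac12\varepsilon^2\,\mathbb E\,D\big(f(\varepsilon X+\cdot)\big)\le\tfrac12\varepsilon^2D_k .$$
Bounded convergence gives $\limsup I/\varepsilon^2\le D(f)/2$.

By (1), the relative entropy of $P_\varepsilon(x)$ from $\mathbb EP_\varepsilon(X)$, divided by $\varepsilon^2$, tends to $\frac12\sum_{i:\,p_i>0}\langle z_i,x\rangle^2/p_i$. Fatou's lemma gives the matching lower bound. ∎

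For example, $D_2=2/\pi$, $D_3=27/(8\pi)$ and $D_4\approx1.413$. Two sign bits give only $4/\pi\approx1.273$.

## 7. Proof of Theorem 2

Constants in this section depend only on $k$, and $\|\cdot\|$ is the $L^2(\gamma)$ norm. Let $f^{(j)}$ be the degree-$j$ Hermite component of $f$. The Ornstein–Uhlenbeck operator is $T_\rho f=\sum_j\rho^jf^{(j)}$, and
$$N_\rho(f)=\frac1k+\eta+\rho|Z|^2+\sum_{j\ge2}\rho^j\|f^{(j)}\|^2 .\tag{13}$$

Let $0<|\rho|\le1/4$, with $\eta=0$ if $\rho>0$. In both cases of the theorem, $\eta/\rho=-\eta/|\rho|$. Put
$$\Gamma=\frac{N_\rho(f)-N_\rho(s)}{\rho}.$$
It suffices to show that, for small $|\rho|$, the condition $\Gamma\ge0$ forces $f$ to be a simplex partition. So assume $\Gamma\ge0$.

### Step 1. Alignment

Since $\|f\|,\|s\|\le1$, (13) gives $\delta+\eta/|\rho|\le2|\rho|$. If $|\rho|\le K_1/K_2$, Lemma 9 then gives $|S-\lambda\Pi|^2\le2K_1|\rho|$. Hence, for small $|\rho|$,
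$$S\succeq\lambda/2\ \text{ on }V,\qquad Z=SO,\qquad OO^T=\Pi .$$
Take $s$ to be the simplex partition defined by this $O$.

Add dummy coordinates if necessary and rotate, so that $x=(y,w)$ with $y\in\mathbb R^k$ and $Ox=\Pi y$. Let $\iota=\iota(y)$ be the index of the largest coordinate of $y$, and put $g_i=y_\iota-y_i\ge0$.

Call $h$ *admissible* if $s+h$ is a quantizer. Then $\sum_ih_i=0$, and $h_i\ge0$ for $i\ne\iota$. Define
$$\Lambda(h)=2\lambda\,\mathbb E\sum_ih_ig_i=-2\lambda\langle Z(h),O\rangle,\qquad \mathcal E(h)=\mathbb E\sum_ih_ig_i\,e^{-|y|^2/8}.$$
We have $0\le2\lambda\mathcal E(h)\le\Lambda(h)$, and $\mathcal E(h)=0$ only if $h=0$ almost everywhere.

For $h=f-s$, expanding the quadratic form $N_\rho$ gives
$$\Gamma=-2\,\mathbb E\sum_ih_ib_i-\frac{\eta}{|\rho|}+|Z(h)|^2+\sum_{j\ge2}\rho^{j-1}\|h^{(j)}\|^2,\tag{14}$$
where $b_i=\big((T_\rho s)_\iota-(T_\rho s)_i\big)/\rho$.

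### Step 2. The linear term

We have $T_\rho s=\pi(\tau y)$ with $\tau=\rho/\sqrt{1-\rho^2}$. Fix $i\ne\iota$. Let $c=\tau y$, and let $c'$ be $c$ with coordinates $i$ and $\iota$ exchanged. Then
$$\pi_i(c)=\pi_\iota(c'),\qquad c-c'=\tau g_i(e_\iota-e_i).$$
By (11),
$$b_i=\frac{g_i}{\sqrt{1-\rho^2}}\int_0^1\Big(w_{\iota i}+\sum_{l\ne\iota}w_{\iota l}\Big)\big(c'+\theta(c-c')\big)\,d\theta .$$
The integrand is continuous, equals $\lambda$ at the origin, and is evaluated at points of norm at most $|\tau||y|$. Hence
$$b_i=(\lambda+o(1))\,g_i\quad\text{as }\rho\to0,\text{ uniformly for bounded }y.\tag{15}$$

Restricting the integral defining $w_{ij}(c)$ to $t\in[|c|,|c|+1]$ shows that $w_{ij}(c)\ge2^{2-k}\varphi(2|c|+1)^2$. So there is $c_0>0$ such that, for small $|\rho|$ and all $y$,
$$b_i\ge c_0\,g_i\,e^{-|y|^2/8}.\tag{16}$$

### Step 3. A dimension-free bound on quadratic terms

We claim there are finite constants $\epsilon_R$ for $R\ge0$, tending to $0$ as $R\to\infty$, with the following property. Every admissible $h$ that vanishes on $\{|y|<R\}$ satisfies
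$$\sum_{j\ge0}4^{-j}\|h^{(j)}\|^2=\|T_{1/2}h\|^2\le\epsilon_R\,\mathcal E(h).\tag{17}$$

Put $m=\sum_{i\ne\iota}h_i\in[0,1]$ and $g_*=\min_{i\ne\iota}g_i$. Then $|h|\le2m$ and $\sum_ih_ig_i\ge mg_*$.

The Mehler kernel of $T_{1/2}$ on $\mathbb R^k$, with one argument fixed at $y$, has $L^2(\gamma)$ norm $Ce^{|y|^2/10}$. In the variable $w$, the operator $T_{1/2}$ is a contraction. Minkowski's inequality therefore gives
$$\|T_{1/2}h\|^2\le C\int\Big(\int m(y,w)\,e^{|y|^2/8}\,d\gamma(y)\Big)^2d\gamma(w).\tag{18}$$

Fix $w$ and $t>0$. Split the inner integral according to whether $g_*\le te^{|y|^2/4}$. In the shell $j\le|y|<j+1$, this condition confines $y$ to $\binom k2$ slabs of width at most $2te^{(j+1)^2/4}$. That part of the integral is thus at most $t\zeta_R$, where
$$\zeta_R=C\sum_{j\ge\lfloor R\rfloor}(j+1)^{k-1}e^{(j+1)^2/4-3j^2/8}.$$
The series converges, so $\zeta_R\to0$ as $R\to\infty$.

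The remaining part is at most $t^{-1}\int mg_*e^{-|y|^2/8}d\gamma(y)$. After optimizing $t$, the square of the inner integral in (18) is at most
$$4\zeta_R\int mg_*e^{-|y|^2/8}\,d\gamma(y).$$
Integrating over $w$ proves (17).

### Step 4. The first-order term

Write $h=f-s=h'+h''$, where $h'=h\,\mathbf 1_{\{|y|<R\}}$. Both parts are admissible. Put
$$f'=s+h',\qquad Z''=Z(h''),\qquad Z'=Z(f')=SO-Z''.$$

By polar decomposition, $\operatorname{tr}S(f')=\langle Z',O'\rangle$ for some $O'$ with $O'O'^T=\Pi$. The arithmetic–geometric mean inequality, weighted by $S$, gives
$$\begin{aligned}\operatorname{tr}S(f')&\le\tfrac12\operatorname{tr}S+\tfrac12\operatorname{tr}(Z'^TS^{-1}Z')\\&=\langle Z',O\rangle+\tfrac12\operatorname{tr}(Z''^TS^{-1}Z'')\\&\le\langle Z',O\rangle+|Z''|^2/\lambda .\end{aligned}$$

Since $Z'=\lambda O+Z(h')$, we also have
$$\Lambda(h')=2\lambda\big((k-1)\lambda-\langle Z',O\rangle\big),\qquad \delta(f')=\Lambda(h')-|Z(h')|^2 .$$
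Finally, $\eta(f')\le2\eta+2|\mathbb Eh''|^2$. Applying (12) to $f'$ now yields
$$|Z(h')|^2\le(1-\kappa)\Lambda(h')+2|Z''|^2+2K_2\eta+2K_2|\mathbb Eh''|^2 .$$

By (17), $|\mathbb Eh''|^2+|Z''|^2\le4\epsilon_R\mathcal E(h'')$. Moreover,
$$|Z(h)|^2\le(1+\kappa/2)|Z(h')|^2+(1+2/\kappa)|Z''|^2 .$$
Combining these bounds gives
$$|Z(h)|^2\le(1-\kappa/2)\,\Lambda(h')+C_1\eta+C_1\epsilon_R\,\mathcal E(h''),\tag{19}$$
where $C_1$ does not depend on $R$.

### Step 5. Conclusion

Fix $R$ so large that $C_1\epsilon_R\le c_0$. For small $|\rho|$, (15) and (16) give
$$2\,\mathbb E\sum_ih_ib_i\ge(1-\kappa/4)\,\Lambda(h')+2c_0\,\mathcal E(h'').$$
By (17) with $R=0$, the last sum in (14) is at most $16|\rho|\epsilon_0\mathcal E(h)$.

Take also $|\rho|\le1/C_1$. Then (14) and (19) give
$$\begin{aligned}0\le\Gamma&\le-\frac\kappa4\Lambda(h')-c_0\mathcal E(h'')+16|\rho|\epsilon_0\mathcal E(h)\\&\le-\Big(\min\{\kappa\lambda/2,\;c_0\}-16\epsilon_0|\rho|\Big)\mathcal E(h).\end{aligned}$$
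For small $|\rho|$ the bracket is positive, so $\mathcal E(h)=0$ and $f=s$ almost everywhere. Every restriction on $|\rho|$ depended only on $k$. ∎
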